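\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{step}{Step}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{coroC}{Corollary C}

\newcommand{\pk}{\mathbb{P}^k}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathcal{H}}
\newcommand{\grp}{\mathcal{G}}
\newcommand{\sing}{\mathrm{Sing}}
\newcommand{\teich}{\mathrm{Teich}}

\title{Thurston's theorem in higher dimension, without expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study topological post-critically finite branched covers of $\pk(\C)$, in any dimension. Under two conditions on the preimages of the post-critical set, we prove that the obstructions to a holomorphic model are one-dimensional. If the return maps on the periodic curves of the post-critical set are non-Euclidean and unobstructed, then Thurston's algorithm converges to a post-critically finite endomorphism with the same virtual endomorphism, hence the same iterated monodromy group. No expansion is assumed, and periodic critical points are allowed.
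\end{abstract}

\maketitle

\section{Introduction}

This paper is about recognizing post-critically finite (PCF) endomorphisms of $\pk$ from topological data. A holomorphic map $f:\pk\to\pk$ of degree $d\geq 2$ is PCF if the forward orbit of its critical set is algebraic.

For $k=1$, Thurston's theorem \cite{DH} decides which post-critically finite branched covers of the sphere have a holomorphic model. One pulls back a complex structure repeatedly. Apart from the Euclidean case, this converges unless a multicurve obstructs it.

For $k\geq2$, the dynamics of PCF endomorphisms was studied by Fornaess and Sibony \cite{FS}, Ueda \cite{Ue}, Jonsson \cite{Jo} and Rong \cite{Ro}. In \cite{As}, Astorg treated three questions in every dimension, under regularity assumptions on the post-critical set. All three have since been settled. PCF maps are PCF all the way down \cite{DLTW}, their multipliers are zero or repelling \cite{Le}, and their Fatou components lie in super-attracting basins \cite{SZ2}.

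The other side of the theory is much less developed. PCF endomorphisms are sparse \cite{GTV}, and most known examples come from Koch's construction \cite{Ko} or from one-dimensional maps \cite{GHK}. The lack of a Thurston theorem in higher dimension is pointed out in \cite{As}, and we know of no published one. (The Thurston-type maps of \cite{LPZ} are studied in relation to quasiregular maps.) Our aim is to prove such a theorem.

\begin{defi}
A \emph{Thurston map} of $\pk$ is a continuous open map $g:\pk\to\pk$ with finite fibers, acting on $H^2(\pk,\Z)$ as multiplication by some $d\geq2$, such that
$$D:=\bigcup_{n\geq1}g^n(C)$$
is an algebraic hypersurface. Here $C$ is the set of points where $g$ is not a local homeomorphism.
\end{defi}

Pulling back the complex structure by $g^n$ gives a normal projective variety $X_n$, in which $g^{-m}(D)$ is algebraic for $m\leq n$. Let $\hyp$ be the set of irreducible components of all the $g^{-m}(D)$, $m\geq0$. These components and their degrees do not depend on $n$.

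\begin{defi}
We say that $g$ is:
\begin{enumerate}
\item \emph{framed} if $\hyp$ contains $k+1$ elements of degree one with no common point;
\item \emph{base point free} if every finite subset of $\pk$ is disjoint from some element of $\hyp$.
\end{enumerate}
\end{defi}

For $k=1$, both conditions hold as soon as $D$ has three points. The first holds whenever $D$ contains $k+1$ independent hyperplanes. The second holds whenever the local degrees of the iterates are bounded, and also for some maps with periodic critical hypersurfaces (Section \ref{sec:ex}).

The pair $(\pk,D)$ has a canonical topological stratification. Each periodic one-dimensional stratum has a closure $E$, called a \emph{periodic curve}. Its normalization carries a marked post-critically finite return map $R_E$ (Section \ref{sec:strata}). We say that $g$ is \emph{non-Euclidean} if no $R_E$ is a torus map or has orbifold $(2,2,2,2)$. We say that $g$ is \emph{unobstructed} if no $R_E$ has a Thurston obstruction.

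We use two notions of equivalence. The maps $g$ and $f$ are \emph{Thurston equivalent} if $\phi_0\circ g=f\circ\phi_1$ for homeomorphisms $\phi_0,\phi_1$ such that $\phi_0^{-1}\phi_1$ is isotopic to the identity through homeomorphisms preserving $D$.

Next, fix $q_0\notin D$, a point $q_1\in g^{-1}(q_0)$, and a path $a$ from $q_0$ to $q_1$ avoiding $D$. The \emph{virtual endomorphism} $\varphi_g$ of $\pi_1(\pk\setminus D,q_0)$ is defined on the loops $\gamma$ whose lift $\tilde\gamma$ at $q_1$ is closed, by $\varphi_g(\gamma)=a\tilde\gamma a^{-1}$. The maps $g$ and $f$ are \emph{combinatorially equivalent} if, for suitable choices, an isomorphism of fundamental groups conjugates $\varphi_g$ to $\varphi_f$. They then have the same iterated monodromy group \cite{Ne}. For $k=1$ this is, together with the peripheral structure, the algebraic form of Thurston equivalence \cite{Ka,Ne}.

\begin{theoA}
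Let $g$ be a framed, base point free, non-Euclidean Thurston map of $\pk$, $k\geq2$.
\begin{enumerate}
\item If $g$ is Thurston equivalent to a holomorphic endomorphism, then $g$ is unobstructed.
\item If $g$ is unobstructed, then $g$ is combinatorially equivalent to a PCF holomorphic endomorphism of $\pk$.
\end{enumerate}
\end{theoA}

The holomorphic model is produced by Thurston's algorithm.

\begin{theoB}
Let $g$ be as in Theorem A, and unobstructed. For large $n$ there are isomorphisms $\psi_n:X_n\to\pk$ such that the holomorphic maps
$$f_n:=\psi_n\circ g\circ\psi_{n+1}^{-1}$$
converge to a PCF endomorphism $f$ of degree $d$. The hypersurfaces $\psi_n(D)$ converge to the post-critical set of $f$.
\end{theoB}

For the post-critical set that arises from moduli spaces, there is nothing to check on curves.

\begin{coroC}
Let $g$ be a Thurston map of $\pk$ whose post-critical set is the braid arrangement, and whose iterates have bounded local degrees. Then $g$ is combinatorially equivalent to a holomorphic endomorphism.
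\end{coroC}

Theorem A falls short of a complete analogue of Thurston's theorem in two ways. We could not remove the two standing conditions, and we do not claim that moduli space maps with periodic critical points are base point free. Also, in (2) we obtain combinatorial equivalence, and we do not know whether it can be upgraded to Thurston equivalence.

The proof uses the rational functions whose divisors are supported on $\hyp$. Sun and Zhao \cite{SZ1} use these units to study Kobayashi hyperbolicity. On each curve cut out by elements of $\hyp$, Thurston's theorem controls them up to a constant. The Hodge index theorem shows that the curves are connected enough for all the constants to match. This gives convergence. The same curves then serve as probes: a degeneration of $D$ in codimension one or two would make marked points collide on one of them.

\subsection*{Outline}
In Section 2 we construct the strata and the return maps. In Section 3 we prove the connectedness result. Section 4 contains the proof of Theorem B. In Section 5 we show that the fundamental group of the complement survives in the limit, and in Section 6 we prove Theorem A. Section 7 discusses examples and Corollary C.

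\subsection*{Notations}
We write $M$ for the topological manifold underlying $\pk$, and $h$ for the positive generator of $H^2(M,\Z)$. An intersection is \emph{proper} if it has the expected dimension. We freely use that a proper intersection of limit hypersurfaces is the limit of the intersections.

\section{Strata and return maps}\label{sec:strata}

\subsection{Pulling back the complex structure}

The map $g^n$ is a covering over $M\setminus D$. The set $g^{-n}(D)$ has topological dimension at most $2k-2$, so it separates $M$ nowhere locally. By the extension theorem of Grauert and Remmert \cite{GR} and the uniqueness of completions \cite{Fo}, there is a unique normal projective structure $X_n$ on $M$ for which $g^n:X_n\to\pk$ is a finite morphism. The maps $g:X_{n+1}\to X_n$ are then holomorphic.

The class $h$ is ample on each $X_n$. So a subset that is an irreducible subvariety of two of these structures gets the same orientation from both. Degrees, local intersection numbers and ramification indices are therefore independent of $n$.

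\begin{lem}\label{lem:frame}
\begin{enumerate}
\item For $n\geq m$, an irreducible component of $g^{-m}(D)$ in $X_m$ is an irreducible component of $g^{-n}(D)$ in $X_n$.
\item If $H_0,\dots,H_k\in\hyp$ have degree one and no common point, then for large $n$ there is an isomorphism $X_n\to\pk$ sending each $H_i$ to $\{x_i=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Z$ be such a component, and $A=g^{-n}(D)\supset Z$. Remove from both sets the singular locus of $Z$ in $X_m$ and that of $A$ in $X_n$. These have topological dimension at most $2k-4$. What remains of $Z$ is a connected manifold, dense in $Z$. It is closed in what remains of $A$, and open by invariance of domain. So it is dense in one irreducible component of $A$.

(2) Let $U$ be the smooth locus of $X_n$. Its complement has real codimension at least $4$ in the manifold $M$, so $H^1(U,\Z)=0$ and $H^2(U,\Z)=\Z h$. A smooth compactification of $U$ then has $b_1=0$, so $\mathrm{Pic}(U)$ injects into $H^2(U,\Z)$. Hence the $H_i$ are linearly equivalent. Having no common point, they define a morphism $X_n\to\pk$ that pulls back the hyperplane class to $h$. It is finite of degree one, so it is an isomorphism.
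\end{proof}

\subsection{The stratification}

Let $\grp_0$ be the group of homeomorphisms of $M$ isotopic to the identity through homeomorphisms preserving $D$. Such an isotopy lifts by $g^m$ to an isotopy starting at the identity \cite{Fo}. Let $\grp_m$ be the group of endpoints of these lifts.

The irreducible components of a pure-dimensional variety are the closures of the connected components of its set of manifold points. So an isotopy preserving such a variety preserves each of its components. Thus $\grp_m$ preserves each component of $g^{-m}(D)$, and by Lemma \ref{lem:frame} we have $\grp_{m+1}\subset\grp_m$. The orbits of $\grp_m$ are called \emph{strata of level $m$}.

\begin{lem}\label{lem:strata}
There are finitely many strata of each level $m$. Each is a connected topological manifold, and an irreducible locally closed subvariety of $X_n$ for all $n\geq m$. Over a stratum $O$ of level $0$ the map $g^m$ is a covering, and the components of $g^{-m}(O)$ are strata of level $m$.
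\end{lem}

\begin{proof}
Fix $j\geq0$ and an algebraic Whitney stratification of $(X_j,D)$. By Thom's isotopy lemma, a point can be moved along any path in its Whitney stratum by an isotopy preserving $D$. So an orbit $O$ of $\grp_0$ is a finite union of Whitney strata. Being homogeneous and constructible, it is a locally closed topological manifold. It is connected, hence irreducible.

The map $g^m:X_{j+m}\to X_j$ is a covering over a dense Zariski open subset $O'$ of $O$, which we take inside one Whitney stratum. By homogeneity it is a covering over $O$. The group $\grp_m$ is transitive on each component of $g^{-m}(O')$, and it can move any point of $g^{-m}(O)$ into $g^{-m}(O')$. Removing a proper subvariety does not disconnect a manifold. So $\grp_m$ is transitive on each component of $g^{-m}(O)$.
\end{proof}

Since $\grp_1\subset\grp_0$, the level $0$ stratum of $x$ has dimension at least that of the level $0$ stratum of $g(x)$. So $g$ maps $0$-dimensional strata of level $0$ to such strata, and closures of $1$-dimensional ones onto such closures.

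Let $E=\overline O$ be a periodic curve, of period $p$. Its normalization $\Sigma_E$ is the end compactification of $O$. Let $P_E=\Sigma_E\setminus O$. Then $g^p$ induces a branched cover $R_E:\Sigma_E\to\Sigma_E$ of degree $d^p$. The finite set $P_E$ is forward invariant and contains its critical values. Obstructions for $R_E$ are always understood in $\Sigma_E\setminus P_E$. We use Thurston's theorem in its marked form.

\begin{theo}[\cite{DH,BCT}]\label{th:thurston}
Let $R$ be an orientation-preserving branched self-cover of $S^2$ of degree at least $2$. Let $P$ be a finite forward invariant set containing its critical values. Assume that the orbifold of $R$ is not $(2,2,2,2)$. Then $R$ is Thurston equivalent rel $P$ to a rational map if and only if it has no Thurston obstruction in $S^2\setminus P$. In that case, the pullback map on $\teich(S^2,P)$ has a unique fixed point, which attracts every orbit.
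\end{theo}

\subsection{Flats}

We define \emph{flats} inductively. The space $M$ is a flat. If $S$ is a flat and $Z\in\hyp$ does not contain $S$, the irreducible components of $S\cap Z$ are flats, called \emph{facets} of $S$. The \emph{flats of $S$} are those obtained from $S$ by taking successive facets. From now on a \emph{curve} is a flat of dimension $1$, and a \emph{vertex} is a flat of dimension $0$. The components of a proper intersection of elements of $\hyp$ are flats.

A flat is invariant under $\grp_m$ for large $m$, so it is the closure of a stratum. Let $E$ be a curve and $\Sigma_E$ its normalization. For large $n$, the structure $X_n$ induces a complex structure $c_n$ on $\Sigma_E$. Call a point of $\Sigma_E$ \emph{special} if it lies over a $0$-dimensional stratum of some level. If a closed $\grp_m$-invariant set does not contain $E$, it meets $E$ in finitely many points, and the points over them are special. The points over a multiple point of $E$ are also special.

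\begin{lem}\label{lem:curve}
Assume that $g$ is non-Euclidean and unobstructed. Let $E$ be a curve and $V\subset\Sigma_E$ a finite set of special points. There are a complex structure $c_\infty$ on $\Sigma_E$ and homeomorphisms $\theta_n$ of $\Sigma_E$, isotopic to the identity rel $V$, with the following property.

Let $u_n$ be meromorphic functions for $c_n$, with a common divisor supported in $V$, and equal to $1$ at a given point of $V$. Then $u_n\circ\theta_n$ converges uniformly, in the spherical metric, to a meromorphic function for $c_\infty$ with the same divisor.
\end{lem}

\begin{proof}
For large $j$, the image $E_0=g^j(E)$ is a periodic curve, and the induced branched cover $\pi:\Sigma_E\to\Sigma_{E_0}$ maps $V$ into $P_{E_0}$. By Lemma \ref{lem:strata}, $\pi$ is unbranched outside $P_{E_0}$.

On $\Sigma_{E_0}$ we have $c_{n+p}=R_{E_0}^*c_n$, where $p$ is the period. By Theorem \ref{th:thurston}, the whole sequence $(c_n)$ converges in $\teich(\Sigma_{E_0},P_{E_0})$. On $\Sigma_E$ we have $c_{n+j}=\pi^*c_n$, so $(c_n)$ converges in $\teich(\Sigma_E,\pi^{-1}(P_{E_0}))$.

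Obtain the $\theta_n$ from a local trivialization of the universal curve near the limit, respecting the marked points. In this family, the locus where a given divisor is principal is closed. On that locus, the normalized function with this divisor varies continuously.
\end{proof}

\section{Connectedness of the union of the curves}

In this section $g$ is framed and base point free. In particular, given finitely many nonempty subsets of $M$, some element of $\hyp$ contains none of them.

\begin{prop}\label{prop:connected}
Let $A$ be a finite union of elements of $\hyp$. Any two curves not contained in $A$ are joined by a finite chain of curves, in which consecutive curves share a vertex outside $A$.
\end{prop}

\begin{proof}
Say that two such curves are \emph{linked} if there is such a chain. We prove by induction on $r$ that, for a flat $S\not\subset A$ of dimension $r$, all curves of $S$ not contained in $A$ are linked. This is trivial for $r=1$, so let $r\geq2$.

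A flat $T\not\subset A$ of dimension at least $2$ has a facet not contained in $A$: cut it by an element of $\hyp$ containing no component of $T\cap A$. So every facet of $S$ not contained in $A$ has curves not contained in $A$, and these are linked by induction. This splits those facets into classes, and we must show that there is only one class.

Two facets $T,T'$ of $S$ are in the same class if they have a common facet $U\not\subset A$. Indeed, for $r=2$ the flat $U$ is a common vertex, and for $r\geq3$ a curve of $U$ is a curve of both.

Suppose that $T'\subset S\cap Z'$ and $T''\subset S\cap Z''$ are facets in different classes. Let $\delta=\deg S$ and $p=\delta+1$. Choose $Z_1,\dots,Z_p\in\hyp$ successively, so that $Z_j$ contains no irreducible component of any of the sets
$$S\cap A,\qquad S\cap Y,\qquad T\cap A.$$
Here $Y$ runs over $Z',Z'',Z_1,\dots,Z_{j-1}$, and $T$ runs over the components of $S\cap Y$. These choices have three consequences.
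\begin{itemize}
\item No component of $S\cap Z_j$ lies in $A$.
\item Each $S\cap Z_j$ has a component in the class of $T'$ and one in the class of $T''$, since $Z_j$ meets $T'$ and $T''$.
\item For $i\neq j$, a component of $S\cap Z_i$ and a component of $S\cap Z_j$ that meet in dimension $r-2$ are in the same class.
\end{itemize}

Fix $n$ so large that all these sets are algebraic in $X_n\simeq\pk$. Let $\Sigma$ be the normalization of a general linear surface section of $S$, and $H$ its hyperplane class, so that $H^2=\delta$. We use Mumford's intersection theory on the normal surface $\Sigma$ \cite{Mu}. Write
$$\frac{1}{\deg Z_j}\,Z_j|_\Sigma=\alpha_j+\beta_j\equiv H,$$
where $\alpha_j$ comes from the facets in the class of $T'$, and $\beta_j$ from the others.

For $i\neq j$, the supports of $\alpha_i$ and $\beta_j$ are disjoint. Hence $\alpha_i\cdot\alpha_j=\alpha_i\cdot H$. By symmetry, $c:=\alpha_i\cdot H$ does not depend on $i$, and $0<c<\delta$.

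Let $\pi:\Sigma\to\PP^2$ be a general linear projection. The divisor $\pi^*\pi_*\alpha_j-\alpha_j$ is effective and has no component in common with $\beta_j$. So
$$\alpha_j\cdot\beta_j\leq\pi^*\pi_*\alpha_j\cdot\beta_j=c(\delta-c),
\qquad\text{and}\qquad \alpha_j^2\geq c-c(\delta-c).$$
The Hodge index theorem, applied to $\alpha=\sum_j\alpha_j$, gives
$$p^2c^2\geq\delta\,\alpha^2\geq\delta\bigl(p^2c-pc(\delta-c)\bigr).$$
This simplifies to $p\leq\delta$, a contradiction.
\end{proof}

\section{Convergence of Thurston's algorithm}\label{sec:conv}

From now on, until Section \ref{sec:ex}, $g$ is framed, base point free and non-Euclidean. Except in the proof of Theorem A(1), it is also unobstructed.

Fix a frame $H_0,\dots,H_k$, and $m_0$ such that $D':=g^{-m_0}(D)$ contains it. Choose $k$ elements of $\hyp$ whose intersection is finite and disjoint from $D'$, and let $q_0$ be a point of this intersection. Fix $q_1\in g^{-1}(q_0)$. It also lies in a finite intersection of $k$ elements of $\hyp$. So $q_0$ and $q_1$ are vertices outside $D'$.

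Let $\psi_n:X_n\to\pk$ be the isomorphism sending each $H_i$ to $\{x_i=0\}$, and $q_0$ to $e=[1:\dots:1]$. For $Z\in\hyp$, let $t_{Z,n}$ be a reduced homogeneous equation of $\psi_n(Z)$.

\begin{proof}[Proof of Theorem B]

\begin{step}\label{st:units}
Let $\Delta$ be a divisor of degree zero supported on finitely many elements of $\hyp$. Let $u_n$ be a rational function on $X_n$ with divisor $\Delta$. If $q,q'$ are vertices outside the support of $\Delta$, then $u_n(q)/u_n(q')$ converges in $\C^*$.
\end{step}

Every vertex lies on a curve. By Proposition \ref{prop:connected}, we may assume that $q$ and $q'$ lie on one curve $E$, which is not in the support of $\Delta$. The divisor of $u_n$ on $\Sigma_E$ is supported on special points and is independent of $n$. So Lemma \ref{lem:curve} applies.

\begin{step}\label{st:psi}
For every vertex $q$, the points $\psi_n(q)$ converge to a point $\psi(q)$. For every curve $E$, and every large enough finite set $V$ of special points, the maps $\psi_n\circ\theta_n$ converge uniformly on $\Sigma_E$ to a holomorphic map $\Psi_E$ of degree $\deg E$. The limits $\psi(q)$ and $\Psi_E$ lie in $\{x_i=0\}$ only if $q$, respectively $E$, lies in $H_i$.
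\end{step}

Apply Step \ref{st:units} to the ratios $x_i/x_j$, which equal $1$ at $q_0$. This gives the statement on vertices. It also shows that each ratio $x_i/x_j$ with $E\not\subset H_i\cup H_j$ converges in $\C^*$ at some vertex of $E$. Lemma \ref{lem:curve} then gives the statement on curves.

\begin{step}\label{st:dense}
The points $\psi(q)$, for $q$ a vertex, are Zariski dense in $\pk$.
\end{step}

Let $\Pi_j=H_{j+1}\cap\dots\cap H_k$. Let $Q_j$ be the union of all finite sets of the form $\Pi_j\cap Z_1\cap\dots\cap Z_j$ with $Z_i\in\hyp$. It consists of vertices. We show by induction that $\psi(Q_j)$ is Zariski dense in $\{x_{j+1}=\dots=x_k=0\}$. This is clear for $j=0$.

Suppose that a nonzero form $P(x_0,\dots,x_j)$ vanishes on $\psi(Q_j)$. Write $P=x_j^bP'$, where $x_j$ does not divide $P'$. Let $q\in Q_{j-1}$ be cut out by $Z_1,\dots,Z_{j-1}$. Then $\Pi_j\cap Z_1\cap\dots\cap Z_{j-1}$ has pure dimension one and no component in $H_j$. Let $E$ be a component through $q$.

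Since $g$ is base point free, $E$ contains infinitely many points of $Q_j$. Take $V$ containing a point over $q$ and points over more than $\deg P\cdot\deg E$ of them. Then $P\circ\Psi_E$ has too many zeros, so it vanishes identically. Since $x_j\circ\Psi_E\not\equiv0$, we get $P'(\psi(q))=0$. So $P'$ vanishes on $\psi(Q_{j-1})$, contradicting the induction hypothesis.

\begin{step}\label{st:poly}
For $Z\in\hyp$, the forms $t_{Z,n}$ can be scaled so that they converge to a nonzero form $t_Z$. Moreover, $t_Z(\psi(q))\neq0$ for every vertex $q\notin Z$.
\end{step}

Let $a=\deg Z$. Along a subsequence, the hypersurfaces $\psi_n(Z\cup H_0)$ converge. So the limits of the vertices of $Z\cup H_0$ lie on a hypersurface, and by Step \ref{st:dense} the limits of the other vertices are Zariski dense. Choose finitely many of the latter whose limits lie on no hypersurface of degree $a$.

Scale $t_{Z,n}$ so that $t_{Z,n}/x_0^a$ equals $1$ at one of the chosen vertices. By Step \ref{st:units}, it converges at all of them. The coefficients of $t_{Z,n}$ thus solve a convergent linear system whose limit has full rank, so they converge. For the last assertion, apply Step \ref{st:units} to $t_{Z,n}/x_i^a$, where $q\notin H_i$, comparing $q$ with a vertex outside $Z\cup D'$.

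We write $Z_\infty$ for the divisor of $t_Z$.

\begin{step}\label{st:empty}
If $Z_0,\dots,Z_k\in\hyp$ have no common point, then neither do $Z_{0,\infty},\dots,Z_{k,\infty}$.
\end{step}

Call a $(k+1)$-tuple \emph{admissible} if its members have no common point, and \emph{good} if their limits have none. The frame is good.

Suppose that $(Z_0',Z_1,\dots,Z_k)$ is admissible and good, and that $(Z_0,Z_1,\dots,Z_k)$ is admissible. The set $Z_{1,\infty}\cap\dots\cap Z_{k,\infty}$ misses a hypersurface, so it is finite. It therefore consists of the points $\psi(q)$, where $q$ runs over the vertices in $Z_1\cap\dots\cap Z_k$. By Step \ref{st:poly}, $t_{Z_0}$ vanishes at none of them. So the second tuple is good too.

Any two admissible tuples are connected by such changes of one entry. Indeed, replace the $i$-th entries of both by the same $W_i\in\hyp$, for $i=0,\dots,k$ in turn. At each stage, choose $W_i$ disjoint from the two finite sets cut out by the other $k$ entries. So every admissible tuple is good.

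\begin{step}
The maps $f_n$ converge to a PCF endomorphism with post-critical set $\bigcup_{Z\subset D}Z_\infty$.
\end{step}

Write $g^*H_i=\sum_Z e_{i,Z}Z$. The $i$-th coordinate of $f_n$ is a constant multiple of
$$F_{i,n}=\prod_Z t_{Z,n+1}^{\,e_{i,Z}}.$$
The constants are determined by $f_n(\psi_{n+1}(q_1))=e$. Since $q_1\notin g^{-1}(H_i)$, Step \ref{st:poly} shows that they can be taken to converge in $\C^*$. The sets $g^{-1}(H_i)$ have no common point, so by Step \ref{st:empty} the limit forms have no common zero. They define an endomorphism $f$ of degree $d$, and $f_n\to f$ uniformly.

The Jacobians converge as well. So the critical set of $f$ is the union of the $Z_\infty$, for $Z$ a component of $C$. By uniform convergence, $f(Z_\infty)=g(Z)_\infty$ as sets for all $Z\in\hyp$. The claim follows, and so does Theorem B.
\end{proof}

Step \ref{st:empty} lets us put the limit hypersurfaces in general position.

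\begin{lem}\label{lem:general}
Given finitely many irreducible subvarieties of $\pk$, there is $Z\in\hyp$ such that $Z_\infty$ contains none of them. Hence, for $j\leq k$, there are $Z_1,\dots,Z_j\in\hyp$ whose limits intersect properly, both with each other and with any given finite family of subvarieties.
\end{lem}

\begin{proof}
Pick a point on each subvariety, say $p$ points in all. Since $g$ is base point free, there are $kp+1$ elements of $\hyp$, any $k+1$ of which have no common point. By Step \ref{st:empty}, each chosen point lies on at most $k$ of their limits. So one limit misses all $p$ points. The second assertion follows by induction on $j$.
\end{proof}

\section{The complement of the limit}\label{sec:equi}

Let $A$ be either $D$ or $D'$. Write $A_n=\psi_n(A)$, and let $A_\infty$ be the limit divisor. By Step \ref{st:poly}, $e\notin A_\infty$.

A fixed loop or homotopy in $\pk\setminus A_\infty$ avoids $A_n$ for large $n$. The fundamental group of $\pk\setminus A_\infty$ is finitely presented. So for large $n$, applying $\psi_n^{-1}$ to loops defines a homomorphism
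$$\beta_n:\pi_1(\pk\setminus A_\infty,e)\longrightarrow\pi_1(M\setminus A,q_0).$$
For each fixed loop $\ell$, we have $\beta_n[\ell]=[\psi_n^{-1}\ell]$ once $n$ is large enough.

\begin{prop}\label{prop:equi}
The divisor $A_\infty$ is reduced, and $\beta_n$ is an isomorphism for large $n$.
\end{prop}

\begin{proof}
We may pass to subsequences throughout, arguing by contradiction for the second assertion.

\emph{The limit is reduced.} Suppose that a component $L$ of $A_\infty$ has multiplicity at least $2$. Project from a general point to $\PP^{k-1}$. The discriminants of the $A_n$ have bounded degree, so we may assume that they converge. Let $\Theta$ be the union of their limit and of the discriminant of the support of $A_\infty$. Over a small ball away from $\Theta$, and for large $n$, $A_n$ is a union of disjoint graphs. At least two of them converge to each sheet of $L$.

By Lemma \ref{lem:general}, there is a complete intersection $Z_1\cap\dots\cap Z_{k-1}$ whose limit is one-dimensional and meets $A_\infty$ in finitely many points, none over $\Theta$. Let $E$ be a component of it, and let $V$ contain all the points of $\Sigma_E$ over $A$. The curve $\Psi_E(\Sigma_E)$ meets $L$, say at $\Psi_E(v)$. Take a small disc $U$ around $v$ such that $U\setminus\{v\}$ misses $V$. By the argument principle, $\psi_n\theta_n(U)$ meets both graphs for large $n$. Since $\theta_n$ fixes $V$, this gives two distinct points of $V$ in $U$, a contradiction.

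\emph{The transverse singularities do not jump.} Project from a very general line, by $\pi:\pk\dashrightarrow\PP^{k-2}$, with fibers the planes $\Lambda_z$. For each $n$, the plane curves $A_n\cap\Lambda_z$ form an equisingular family outside a hypersurface $\Theta_n$ of bounded degree. We may assume that the $\Theta_n$ converge to some $\Theta$. We enlarge $\Theta$ so that the $A_\infty\cap\Lambda_z$ are also equisingular outside it. For $k=2$ there is a single plane, and $\Theta$ is empty.

For $z\notin\Theta$, the singular points of $A_\infty\cap\Lambda_z$ lie on the components of $\sing(A_\infty)$ of dimension $k-2$. Let $\Xi$ be such a component. By Lemma \ref{lem:general}, there is a complete intersection $S=Z_1\cap\dots\cap Z_{k-2}$ whose limit $S_\infty$ is a surface, meets $A_\infty$ and $\Xi$ properly, and misses $\Xi\cap\pi^{-1}(\Theta)$.

Let $y\in S_\infty\cap\Xi$. Choose a neighborhood $W\times B$ of $y$, where $W$ is a small ball of parameters $z$ away from $\Theta$, $B$ is a Milnor ball in the fiber, and $\Xi=W\times\{0\}$. For large $n$, $A_n$ is a small smooth perturbation of $A_\infty$ outside a thin tube around $\Xi$. The normalization of $A_n\cap(W\times B)$ is a trivial bundle over $W$. Its fiber $F_n$ is the normalization of a slice $A_n\cap(\{z\}\times B)$, and has one boundary circle for each branch of $A_\infty$ at $y$. The points of $F_n$ over the singular points of the slice sweep out disjoint sections, inside the tube.

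Fix a branch of $A_\infty$ at $y$. It contains a branch of $S_\infty\cap A_\infty$ through $y$, which is not contained in $\Xi$. This branch is $\Psi_E(U)$, for a component $E$ of $S\cap A$ and a small disc $U\subset\Sigma_E$.

Here we take $V$ to contain all points of $\Sigma_E$ over which the pair $(M,A)$ is not locally flat. These points are special and finite in number, because the non-flat locus is closed and $\grp_{m_0}$-invariant and does not contain $E$. We take $U$ so small that it contains at most one point of $V$, namely its center. We take the tube thin enough to miss $\Psi_E(\partial U)$.

The loop $\Psi_E(\partial U)$ winds a positive number of times around $\Xi$ in the chosen branch. Lift $\psi_n\theta_n|_U$ to the normalization of $A_n$, and project it to $F_n$. We get a map $U\to F_n$ whose boundary lies in a collar, and is a positive multiple of the corresponding boundary circle. So that component of $F_n$ is a disc, and $U$ meets every section lying in it.

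Along such a section $(M,A)$ is not locally flat, since the link of a plane curve singularity is nontrivial. So the meeting points belong to $V$, and there is at most one section in that disc.

Thus $F_n$ is a union of discs, each with at most one point over a singular point of the slice. The images of any two discs meet, because their boundaries are linked. So the slice of $A_n$ is contractible and has at most one singular point. Smoothing it gives the Milnor fiber of the slice of $A_\infty$. Comparing Euler characteristics, the two slices have the same Milnor number.

By equisingularity in $z$, this equality propagates along the connected set $\Xi\setminus\pi^{-1}(\Theta)$. Therefore, for fixed $z\notin\Theta$ and large $n$, the curves $A_n\cap\Lambda_z$ and $A_\infty\cap\Lambda_z$ have the same total Milnor number.

\emph{Conclusion.} The reduced plane curves with given degree and total Milnor number form a semialgebraic set, which is therefore locally path connected. Along a path in this set, the pair formed by the plane and the curve is topologically trivial \cite{LR,Di}. So $A_n\cap\Lambda_z$ is joined to $A_\infty\cap\Lambda_z$ by a short equisingular path, and the natural map between the fundamental groups of their complements is an isomorphism.

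Choose $z$ very general. By the Zariski--Lefschetz theorem \cite{Di,GM}, a general plane section computes the fundamental group of a hypersurface complement. This applies to $A_\infty$ and to every $A_n$ at once, so $\beta_n$ is an isomorphism.
\end{proof}

\section{The virtual endomorphism of the limit}

The isomorphisms $\beta_n$ could a priori keep twisting as $n$ grows. We now exclude this.

A \emph{skeleton path} is a finite concatenation of images of arcs in surfaces $\Sigma_E$, where $E$ is a curve and each arc joins two special points. Suppose that such a path $a$ avoids $D'$. For each arc, let $V$ contain its endpoints and all the points over $D'$. Then $\theta_n$ does not change the homotopy class of the arc in $M\setminus D'$, rel its endpoints. Also, $\psi_n\theta_n$ converges on the arc to a path avoiding $D'_\infty$, by Lemma \ref{lem:curve} and Step \ref{st:poly}.

So $\psi_n(a)$ is homotopic in $\pk\setminus\psi_n(D')$, rel endpoints, to paths that converge uniformly to a path $\Psi(a)$ in $\pk\setminus D'_\infty$.

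\begin{prop}\label{prop:stable}
For $A=D$ and for $A=D'$, the sequence $(\beta_n)$ is eventually constant.
\end{prop}

\begin{proof}
Every loop in $\pk\setminus D_\infty$ can be moved off $D'_\infty$, so it is enough to treat $A=D'$. Let $G=\pi_1(M\setminus D',q_0)$. Let $G_0$ be the subgroup of those $\gamma$ for which $\beta_n^{-1}(\gamma)$ is eventually constant. Since $G$ is finitely generated, it suffices to show that $G_0=G$. By the remark above, $G_0$ contains all skeleton loops avoiding $D'$.

By Lemma \ref{lem:general}, there is a complete intersection $\Gamma=Z_1\cap\dots\cap Z_{k-1}$ whose limit is one-dimensional, meets $D'_\infty$ in a finite set, and misses $\sing(D'_\infty)$. For large $n$, $\Gamma$ meets $D'$ only at smooth points in $X_n$.

Every neighborhood of $\Gamma$ in $X_n$ contains a general complete intersection curve. By the Lefschetz theorem \cite{GM}, the fundamental group of the complement of $D'$ in such a curve maps onto $G$. Take the neighborhood thin. Then every element of $G$ is represented, up to a change of base point, by a concatenation of paths of two kinds:
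\begin{itemize}
\item paths in $\Gamma\setminus D'$;
\item short paths in $M\setminus D'$ near a point of $\Gamma\cap D'$.
\end{itemize}
By Proposition \ref{prop:connected}, each component of $\Gamma$ is joined to $q_0$ by a skeleton path avoiding $D'$. So $G$ is generated by skeleton loops, together with loops
$$\lambda=a\,s\,b^{-1}$$
of the following form. The paths $a$ and $b$ are skeleton paths from $q_0$ to a point $q\in\Gamma\cap D'$. They avoid $D'$ before reaching $q$, and are stopped just before $q$. The path $s$ joins their ends in an arbitrarily small neighborhood of $q$, avoiding $D'$.

Let $B$ be a small ball around the smooth point $\psi(q)$ of $D'_\infty$. Since $D'_\infty$ is reduced, $\psi_n(D')$ converges smoothly to it in $B$. Apply the isotopies $\theta_n$ to the arcs of $a$ and $b$. They fix the points over $q$, so they only change $s$ into another short path near $q$. Hence, for large $n$,
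$$\beta_n^{-1}(\lambda)=[\Psi(a)\,s_n\,\Psi(b)^{-1}],$$
where $\Psi(a)$ and $\Psi(b)$ are stopped at fixed points of $B$, and $s_n$ is a path in $B\setminus D'_\infty$.

We have $\pi_1(B\setminus D'_\infty)=\Z$. Let $Z$ be the component of $D'$ through $q$, and $Z'$ another component, which exists because $D'$ contains the frame. The homotopy class of $s_n$ is determined by the winding number of
$$t_Z^{\deg Z'}\big/\,t_{Z'}^{\deg Z}$$
along the whole loop. This winding number is the linking number of $\lambda$ with the null-homologous cycle $(\deg Z')Z-(\deg Z)Z'$, which does not depend on $n$. So $\lambda\in G_0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
(1) Suppose that $\phi_0\circ g=f\circ\phi_1$, with $f$ holomorphic. Then $\phi_0(D)$ is the post-critical set of $f$, and $\phi_0$ maps strata to strata. Lifting the isotopy gives $\phi_0\circ g^p=f^p\circ\phi_p$, where $\phi_0^{-1}\phi_p\in\grp_0$. The isotopy preserves every stratum. So each $R_E$ is Thurston equivalent rel $P_E$ to a rational map, possibly after complex conjugation. By Theorem \ref{th:thurston}, it has no obstruction.

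(2) Let $f$ be given by Theorem B. Take $A=D$, and let $\beta$ be the eventual value of $\beta_n$. It is an isomorphism by Proposition \ref{prop:equi}. By Proposition \ref{prop:connected}, there is a skeleton path $a$ from $q_0$ to $q_1$ avoiding $D'$. Define $\varphi_g$ using $(q_0,q_1,a)$, and $\varphi_f$ using $(e,\psi(q_1),\Psi(a))$.

Let $\ell$ be a loop at $e$ avoiding $D_\infty$, and $\tilde\ell$ its lift by $f$ starting at $\psi(q_1)$. For large $n$, the lift $\ell_n$ of $\ell$ by $f_n$ starting at $\psi_{n+1}(q_1)$ is uniformly close to $\tilde\ell$. It is closed if and only if $\tilde\ell$ is. Moreover, $\psi_{n+1}^{-1}\ell_n$ is the lift of $\psi_n^{-1}\ell$ by $g$ starting at $q_1$. So $\beta$ maps the domain of $\varphi_f$ onto that of $\varphi_g$, and on this domain
$$\varphi_g(\beta_n[\ell])=\beta_{n+1}(\varphi_f[\ell])$$
for large $n$. Since $\beta_n=\beta_{n+1}=\beta$, the virtual endomorphisms are conjugate.
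\end{proof}

\section{The case of symmetric products and moduli spaces}\label{sec:ex}

We end by checking the standing conditions on some classes of maps.

\begin{lem}\label{lem:bounded}
If the local degrees of the iterates of a Thurston map $g$ are bounded, then $g$ is base point free.
\end{lem}

\begin{proof}
Let $N$ be a bound for the local degrees, and $b$ a bound for the number of local branches of $D$. At any point, $g^{-m}(D)$ has at most $Nb$ local branches. These sets increase with $m$, so each point lies on at most $Nb$ elements of $\hyp$. On the other hand, $\deg g^{-m}(D)\geq d^m\deg D/N$, so $\hyp$ is infinite.
\end{proof}

Let $R$ be a post-critically finite branched cover of the sphere, whose post-critical set $P$ has at least three points. It induces a Thurston map $g$ of $\pk=\mathrm{Sym}^k\PP^1$, as in \cite{GHK} in the holomorphic case.

For $a\in\PP^1$, let $H_a$ be the hyperplane of divisors containing $a$. The post-critical set of $g$ is the union of the discriminant and of the $H_a$ with $a\in P$. The set $\hyp$ contains $H_a$ for every $a$ in the infinite set $\bigcup_m R^{-m}(P)$, and a point lies on at most $k$ of these hyperplanes. So $g$ is framed and base point free. If $R$ has a periodic critical point, then $g$ has a periodic critical hyperplane.

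The periodic curves have the form $\{j\cdot x+Q:x\in\PP^1\}$, where $Q$ is a divisor supported on $P$. Their return maps are iterates of $R$. So both obstructed and unobstructed maps occur in every dimension.

Finally, consider the braid arrangement $\bigcup_{i<j}\{z_i=z_j\}$ in $\pk=\PP(\C^{k+2}/\C(1,\dots,1))$. Its complement is the moduli space $\mathcal M_{0,k+3}$, on which Koch's construction \cite{Ko} takes place.

\begin{proof}[Proof of Corollary C]
The arrangement contains $k+1$ independent hyperplanes, so $g$ is framed. It is base point free by Lemma \ref{lem:bounded}. The strata are indexed by the partitions of $\{1,\dots,k+2\}$ with at least two blocks.

A one-dimensional stratum corresponds to a partition into three blocks, and is a line minus three points. A sphere with three marked points carries no essential non-peripheral curve and no $(2,2,2,2)$ orbifold. So $g$ is non-Euclidean and unobstructed, and Theorem A applies.
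\end{proof}

\end{document}
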